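\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exmp}{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Coverings of smooth proper schemes over the integers]
{Holomorphic forms and fundamental groups of smooth proper schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

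\begin{abstract}
Let $X$ be a smooth projective variety over $\QQ$ with good reduction at every prime. We prove that a non-zero holomorphic form on $X$, of any degree, does not lie in the ideal generated by holomorphic one-forms on any generically finite covering of $X$. No assumption is made on the reduction of the covering.

As an application we show that if the canonical class of $X$ is numerically trivial, then $X(\CC)$ has finite fundamental group, provided that $\dim X\le5$ or that the Beauville--Bogomolov decomposition has no Calabi--Yau factor of odd dimension. We also bound the irregularity of \'etale coverings of $X$ when $X$ has Kodaira dimension zero or nef anticanonical class.
\end{abstract}

\maketitle

\section*{Introduction}

A smooth, projective, geometrically connected variety $X$ over $\QQ$ has \emph{everywhere good reduction} if it has a smooth proper model over $\ZZ_p$ for every prime $p$. The problem of describing such varieties goes back to Shafarevich and Grothendieck (see the introduction of \cite{Sch}). The main restrictions in the literature are the following:
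\begin{itemize}
\item $X$ is not a non-zero abelian variety, by Fontaine \cite{F1} and Abrashkin \cite{A1};
\item more generally, $h^{p,q}(X)=0$ for $p\ne q$ and $p+q\le3$, by the same authors \cite{F2,A2};
\item $X$ is not the generic fiber of a family of Enriques surfaces over $\ZZ$, by Schr\"oer \cite{Sch}.
\end{itemize}
A recent account of the case of surfaces is given in \cite{BMP}.

In particular $b_1(X)=0$, and it is natural to ask whether $X(\CC)$ can have infinite fundamental group. For varieties with numerically trivial canonical class, the question is whether an abelian variety can split off a finite \'etale covering. The theorem of Fontaine and Abrashkin does not apply to the covering, which may have bad reduction at the primes dividing its degree. The same difficulty, for the K3 covering at the prime $2$, is what makes Schr\"oer's theorem hard.

We avoid this difficulty by proving a statement about all coverings, whatever their reduction or field of definition. If $X$ has everywhere good reduction and $\pi\colon Y\to X_\CC$ is a generically finite covering, then
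\[
\pi_*(\alpha\wedge\eta)=0
\]
for every holomorphic one-form $\alpha$ and every holomorphic form $\eta$ on $Y$ (Theorem~\ref{thm:trace}). For $Y=X_\CC$ and $\eta=1$ this is the vanishing of $b_1(X)$. There is no bound on the degree of $\eta$, because we apply Fontaine's theorem to constituents of the endomorphism algebra of the cohomology of $X$, and not to the cohomology itself.

For $X$ of dimension $n$ with everywhere good reduction we deduce the following.
\begin{itemize}
\item If $K_X$ is numerically trivial, then $\pi_1(X(\CC))$ is finite, unless $n\ge6$ and the Beauville--Bogomolov decomposition has a Calabi--Yau factor of odd dimension (Theorem~\ref{thm:K}).
\item If $X$ has Kodaira dimension zero or $-K_X$ is nef, then every finite \'etale covering of $X_\CC$ has irregularity zero or at most $n-5$. If $-K_X$ is nef and $n\le5$, then $\pi_1(X(\CC))$ is finite (Theorem~\ref{thm:irr}).
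\end{itemize}
These results fall short of a complete answer even when $K_X$ is numerically trivial. The case that we cannot treat is described in Remark~\ref{rem:open}.

In Section~\ref{sec:gal} we recall Fontaine's theorem and derive two properties of Galois representations with good reduction. Section~\ref{sec:forms} contains the proof of the vanishing theorem. In Section~\ref{sec:pi} we apply it to fundamental groups.

\section{Galois representations with good reduction}\label{sec:gal}

Fix embeddings $\Qb\subset\CC$ and $\Qb\subset\Qb_7$. For a number field $K\subset\Qb$ put $G_K=\operatorname{Gal}(\Qb/K)$. By a \emph{representation} of $G_K$ we mean a continuous representation on a finite-dimensional vector space over $\Qb_7$.

All our representations are de Rham at the places above $7$. Their \emph{weights} are the Hodge--Tate weights with respect to the fixed embedding $K\subset\Qb_7$, normalized so that the cyclotomic character $\chi$ has weight $-1$. The multiset of weights is compatible with exact sequences, tensor products and duals, and it does not change when $K$ is enlarged.

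For a smooth projective variety $Z$ over $K$ we write $H^i(Z)=H^i(Z(\CC),\Qb)$. For a subspace $V\subset H^i(Z)$ we put
\[
V_7=V\otimes_{\Qb}\Qb_7\subset H^i_{\text{\'et}}(Z_{\Qb},\Qb_7),\qquad
V^{p,q}=(V\otimes_{\Qb}\CC)\cap H^{p,q}(Z).
\]
The Hodge--Tate decomposition \cite{Fa2} is compatible with pull-backs, cup products and Poincar\'e duality. This has the following consequence.
\begin{itemize}
\item[(HT)] Let $V\subset H^i(Z)$ be the image of a $\Qb$-linear combination of maps composed of pull-backs, cup products and push-forwards along generically finite morphisms, all defined over $K$. Then $V_7$ is stable under $G_K$, we have $V\otimes\CC=\bigoplus V^{p,q}$, and the weight $p$ occurs in $V_7$ with multiplicity $\dim V^{p,i-p}$.
\end{itemize}
Indeed, the same formula defines a map on Hodge cohomology over $\Qb$. Both multiplicities equal the dimension of the part of its image lying in $H^{i-p}(Z_{\Qb},\Omega^p)$.

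\begin{defn}
A representation of $G_\QQ$ is \emph{good} if it is unramified outside $7$ and crystalline at $7$.
\end{defn}

Sums, subquotients, tensor products and duals of good representations are good. If $X$ has everywhere good reduction, then $H^i(X)_7$ is good for every $i$, by smooth proper base change and the crystalline comparison theorem \cite{Fa3}.

\begin{theorem}[Fontaine \cite{F2}]\label{thm:F}
If the weights of a good representation lie in an interval of length $3$, then each of its composition factors is a power of $\chi$. If $X$ has everywhere good reduction, then $h^{p,q}(X)=0$ for $p\neq q$ and $p+q\le3$.
\end{theorem}

Fontaine works with coefficients in $\QQ_7$ and with a fixed interval of weights. To obtain the form above, take a model over a finite extension of $\QQ_7$, regard it as a $\QQ_7$-vector space, and twist by a power of $\chi$.

The next lemma is a well-known consequence of Minkowski's theorem.

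\begin{lemma}\label{lem:conn}
Let $W$ be a good representation and $K$ a number field. Every subspace of $W$ stable under $G_K$ is stable under $G_\QQ$.
\end{lemma}

\begin{proof}
Let $\mathbf H\subset\operatorname{GL}(W)$ be the Zariski closure of the image of $G_\QQ$. Every algebraic representation of $\mathbf H$ is a subquotient of a sum of representations $W^{\otimes a}\otimes(W^\vee)^{\otimes b}$, so it is good. Apply this to a faithful representation of the finite group $\mathbf H/\mathbf H^0$. A crystalline representation with finite image is unramified. Hence $\mathbf H/\mathbf H^0$ is the Galois group of an extension of $\QQ$ unramified at all primes, and so it is trivial.

The Zariski closure of the image of $G_K$ has finite index in the connected group $\mathbf H$. Therefore it equals $\mathbf H$.
\end{proof}

In particular, an irreducible good representation remains irreducible on $G_K$, and every $G_K$-subquotient of a good representation is the restriction of a good representation.

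\begin{prop}\label{prop:sym}
Let $X$ have everywhere good reduction, and let $V\subset H^i(X)$ be a subspace such that $V_7$ is stable under $G_K$ for some number field $K$. Then $\dim V^{p,q}=\dim V^{q,p}$ for all $p,q$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:conn}, the space $V_7$ is stable under the complex conjugation $c\in G_\QQ$. Let $F_\infty$ be the antiholomorphic involution of $X(\CC)$ given by the real structure. Under the comparison of \'etale and singular cohomology, $c$ acts as the linear extension of $F_\infty^*$. Hence $F_\infty^*V=V$. The $\CC$-linear extension of $F_\infty^*$ interchanges $H^{p,q}(X)$ and $H^{q,p}(X)$.
\end{proof}

Since $V$ has coefficients in $\Qb$, this is stronger than the usual Hodge symmetry. For instance, its conclusion fails for an eigenspace of complex multiplication on an elliptic curve.

The second property says that good representations are independent of abelian varieties. The proof follows the familiar pattern of comparing adjoint representations, used by Serre \cite{Se} for pairs of elliptic curves.

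\begin{prop}\label{prop:irr}
Let $W$ be an irreducible good representation, and let $U$ be an irreducible representation of $G_K$ with weights in $\{0,1\}$. Then $W\otimes U^\vee$ is an irreducible representation of $G_K$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:conn}, $W$ is irreducible as a representation of $G_K$. In characteristic zero a tensor product of semisimple representations is semisimple (Chevalley). So $W\otimes U^\vee$, $\End W$ and $\End U$ are semisimple, and it suffices to show that
\[
\End_{G_K}(W\otimes U^\vee)\cong\Hom_{G_K}(\End U,\End W)
\]
has dimension one.

Let $S\subset\End W$ be an irreducible $G_K$-subrepresentation that also occurs in $\End U$. By Lemma~\ref{lem:conn} applied to $\End W$, it is a good representation of $G_\QQ$. Its weights lie in $\{-1,0,1\}$, because those of $\End U$ do. Theorem~\ref{thm:F} gives $S\cong\chi^k$ for some $k\in\ZZ$. An embedding of $\chi^k$ into $\End W$ gives an isomorphism $W\otimes\chi^k\cong W$. Comparing determinants we get $k=0$.

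Thus the only common constituent of $\End U$ and $\End W$ is the trivial representation. By Schur's lemma it occurs once in each.
\end{proof}

\section{Holomorphic forms on coverings}\label{sec:forms}

For a smooth projective complex variety $Y$ put
\[
\Omega(Y)=\bigoplus_{p\ge0}H^0(Y,\Omega^p_Y),
\]
and let $I(Y)\subset\Omega(Y)$ be the ideal generated by $H^0(Y,\Omega^1_Y)$. Both are birational invariants. By a \emph{covering} of $X_\CC$ we mean a surjective, generically finite morphism $\pi\colon Y\to X_\CC$ from a smooth, connected, projective variety.

\begin{theorem}\label{thm:trace}
Let $X$ have everywhere good reduction and let $\pi\colon Y\to X_\CC$ be a covering. Then $\pi_*I(Y)=0$. Consequently, the map
\[
\pi^*\colon\Omega(X_\CC)\lra\Omega(Y)/I(Y)
\]
is injective.
\end{theorem}

\begin{proof}
The second assertion follows from the first, since $\pi_*\pi^*$ is multiplication by $\deg\pi$.

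Fix $i\ge1$ and consider the morphism of Hodge structures
\[
\varphi\colon H^1(Y,\QQ)\otimes H^{i-1}(Y,\QQ)\lra H^i(X(\CC),\QQ),\qquad
a\otimes b\longmapsto\pi_*(a\cup b).
\]
The $(i,0)$-part of its image is the part of $\pi_*I(Y)$ of degree $i$. We have to show that it vanishes.

First we reduce to a covering defined over $\Qb$. The pair $(Y,\pi)$ is a member of a family of coverings $\pi_s\colon Y_s\to X$, smooth and projective over a smooth irreducible variety $S$ over $\Qb$. The maps $\varphi_s$ form a morphism from a local system on $S(\CC)$ to a constant one. Since $S(\CC)$ is connected, the image of $\varphi_s$ does not depend on $s$. We may therefore replace $Y$ by $Y_s$ for some $s\in S(\Qb)$.

Let $A$ be the Albanese variety of $Y$. Choose a number field $K$ over which $Y$, $\pi$, the Albanese map and all endomorphisms of $A$ are defined. The primitive central idempotents $e$ of the semisimple algebra $\End(A)\otimes\Qb$ give a decomposition
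\[
H^1(Y)=H^1(A)=\bigoplus_e H_e .
\]
By Faltings \cite{Fa1}, the representation $H^1(A)_7$ is semisimple and its commutant is spanned by the endomorphisms of $A$. Hence each $(H_e)_7$ is a sum of copies of a single irreducible representation $U_e$ of $G_K$. Extending $\varphi$ linearly, put
\[
V_e=\varphi\bigl(H_e\otimes H^{i-1}(Y)\bigr)\subset H^i(X).
\]
Property (HT) applies to $H_e$ and $V_e$. It is enough to prove that $V_e^{i,0}=0$ for every $e$. We distinguish two cases.

\smallskip
\emph{Case 1: $H_e^{0,1}=0$.} Then $H_e\otimes H^{i-1}(Y)$ has no component of type $(0,i)$, so $V_e^{0,i}=0$. Proposition~\ref{prop:sym} gives $V_e^{i,0}=0$.

\smallskip
\emph{Case 2: $H_e^{0,1}\ne0$.} Then $0$ is a weight of $U_e$. Suppose that $V_e^{i,0}\neq0$. Then $(V_e)_7$ has an irreducible subquotient $W$ in which the weight $i$ occurs. By Lemma~\ref{lem:conn}, $W$ is the restriction of an irreducible good representation.

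As $(V_e)_7$ is a quotient of a sum of copies of $U_e\otimes H^{i-1}(Y)_7$, there is an irreducible subquotient $M$ of $H^{i-1}(Y)_7$ such that $W$ is a subquotient of $U_e\otimes M$. The latter representation is semisimple, so
\[
\Hom_{G_K}(W\otimes U_e^\vee,M)=\Hom_{G_K}(W,U_e\otimes M)\neq0 .
\]
By Proposition~\ref{prop:irr} the representation $W\otimes U_e^\vee$ is irreducible. Hence it is isomorphic to $M$, and $i-0=i$ is a weight of $M$. This is impossible, because all weights of $H^{i-1}(Y)_7$ are at most $i-1$.
\end{proof}

We say that a variety of dimension $n$ is \emph{dominated by a product with a curve} if it is the target of a dominant rational map from $C\times Z$, where $C$ is a curve and $Z$ is any variety of dimension $n-1$.

\begin{cor}\label{cor:curve}
If $X$ has everywhere good reduction and $p_g(X)>0$, then $X_\CC$ is not dominated by a product with a curve.
\end{cor}

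\begin{proof}
We may take $C$ and $Z$ smooth and projective. Resolving the map gives a covering $Y$ birational to $C\times Z$. Every form of top degree on $Y$ lies in $I(Y)$, contrary to Theorem~\ref{thm:trace}.
\end{proof}

\begin{exmp}
A Calabi--Yau manifold with an isotrivial elliptic fibration has no model over $\QQ$ with everywhere good reduction, whatever its dimension. This covers every Calabi--Yau manifold birational to a finite quotient of $E\times Z$ with $E$ an elliptic curve, as in the Borcea--Voisin construction. Nothing is assumed about $Z$.
\end{exmp}

\section{Fundamental groups}\label{sec:pi}

Throughout this section $X$ has everywhere good reduction and dimension $n$. \'Etale coverings are finite and connected.

\subsection{Free spaces of one-forms}

\begin{defn}
A subspace $L\subset H^0(Y,\Omega^1_Y)$ is \emph{free} if $\Omega(Y)$ is a free module over the exterior algebra $\bigwedge L$.
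\end{defn}

\begin{lemma}\label{lem:free}
The subspace $L$ is free in each of the following cases:
\begin{enumerate}
\item $Y$ is birational to $A\times F$, where $A$ is an abelian variety and $F$ is smooth and projective, and $L=H^0(A,\Omega^1_A)$;
\item no non-zero form in $L$ has a zero on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) we have $\Omega(Y)=\bigwedge L\otimes\Omega(F)$.

In case (2) the complex $(\Omega(Y),\wedge\,\alpha)$ is exact for every non-zero $\alpha\in L$, by Green and Lazarsfeld \cite[Prop.~3.4]{GL}. A finite-dimensional graded module over a complex exterior algebra with this property is free \cite[\S3]{AAH}.
\end{proof}

\begin{prop}\label{prop:odd}
Suppose that an \'etale covering $\pi\colon Y\to X_\CC$ has a free space of one-forms of dimension $q\ge1$. Then $X_\CC$ has a non-zero holomorphic form of odd degree $i$ with
\[
5\le i\le n-q .
\]
\end{prop}

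\begin{proof}
Let $L$ be the free space. The graded module $\Omega(Y)$ has a homogeneous basis, so
\[
\sum_p h^{p,0}(Y)\,t^p=(1+t)^qP(t),
\]
where $P$ is the Poincar\'e polynomial of $\Omega(Y)/(L\wedge\Omega(Y))$. It follows that $\deg P\le n-q$ and, on putting $t=-1$, that $\chi(\mathcal O_Y)=0$.

As $\pi$ is \'etale, $\chi(\mathcal O_Y)=\deg\pi\cdot\chi(\mathcal O_X)$, and so $\chi(\mathcal O_X)=0$. Since $h^{0,0}(X)=1$, there is a non-zero holomorphic form $\omega$ on $X_\CC$ of some odd degree $i$. Theorem~\ref{thm:F} gives $i\ge5$. By Theorem~\ref{thm:trace}, the form $\pi^*\omega$ does not lie in $L\wedge\Omega(Y)$. Hence $i\le\deg P$.
\end{proof}

\begin{theorem}\label{thm:irr}
Let $Y$ be an \'etale covering of $X_\CC$ and put $q(Y)=h^{1,0}(Y)$.
\begin{enumerate}
\item If $Y$ has $q\geq1$ holomorphic one-forms that are linearly independent at every point, then $q\le n-5$.
\item If $X$ has Kodaira dimension zero, or if $-K_X$ is nef, then $q(Y)=0$ or $q(Y)\le n-5$.
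\item If $-K_X$ is nef and $n\le5$, then $\pi_1(X(\CC))$ is finite.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:free}(2) and Proposition~\ref{prop:odd}.

Both hypotheses in (2) pass from $X$ to $Y$. If $Y$ has Kodaira dimension zero, we use Ueno's Conjecture K, proved by Cao and P\u aun \cite[\S5]{CP}. It states that an \'etale covering of $Y$ is birational to a product $A\times F$ with $A$ isogenous to the Albanese variety of $Y$. So Lemma~\ref{lem:free}(1) and Proposition~\ref{prop:odd} apply. If $-K_Y$ is nef, then the Albanese map of $Y$ is a locally trivial fibration by a theorem of Cao \cite{Cao}. In particular it is a submersion, and (1) applies.

In the situation of (3), all \'etale coverings have irregularity zero by (2). Hence every subgroup of finite index in $\pi_1(X(\CC))$ has finite abelianization. This finitely generated group is virtually nilpotent by a theorem of P\u aun \cite{Pa}, so it is finite.
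\end{proof}

\subsection{Varieties with numerically trivial canonical class}

If $K_X$ is numerically trivial, then by the Beauville--Bogomolov theorem \cite{Be} there is an \'etale covering of $X_\CC$ of the form
\begin{equation}\label{eq:BB}
Y=A\times\prod_j S_j\times\prod_k Z_k .
\end{equation}
Here $A$ is an abelian variety and the other factors are simply connected. Each $S_j$ is irreducible holomorphic symplectic, so $\Omega(S_j)$ is generated by a two-form. Each $Z_k$ is a Calabi--Yau manifold of dimension at least $3$, so $\Omega(Z_k)$ is spanned by $1$ and a volume form. The group $\pi_1(X(\CC))$ is finite exactly when $A=0$.

\begin{theorem}\label{thm:K}
Assume that $K_X$ is numerically trivial. Then $\pi_1(X(\CC))$ is finite in each of the following cases:
\begin{enumerate}
\item $n\le5$;
\item no factor $Z_k$ in \eqref{eq:BB} has odd dimension;
\item every factor $Z_k$ of odd dimension is dominated by a product with a curve.
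\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $A\ne0$. By Lemma~\ref{lem:free}(1) and Proposition~\ref{prop:odd} we have $n\ge5+\dim A\ge6$, and $X_\CC$ has a non-zero holomorphic form $\omega$ of odd degree. This proves (1).

Case (2) is a special case of (3). In case (3), replace each factor $Z_k$ of odd dimension by a covering birational to a product with a curve. We get a covering $Y'\to Y$. By the K\"unneth formula, a form of odd degree on $Y$ is a sum of products, each containing a one-form from $A$ or the volume form of some $Z_k$ of odd dimension. Both kinds of factors pull back to elements of $I(Y')$. So the pull-back of $\omega$ lies in $I(Y')$, which contradicts Theorem~\ref{thm:trace}.
\end{proof}

The following example shows that already in dimension five this goes beyond the restriction on Hodge numbers in Theorem~\ref{thm:F}.

\begin{exmp}
Let $\iota$ be the involution of $\PP^9$ that changes the signs of five coordinates, and let $Z$ be the intersection of five general $\iota$-invariant quadrics. Then $Z$ is a smooth Calabi--Yau fourfold. It misses the two fixed spaces $\PP^4$, so $\iota$ acts freely on $Z$. For an elliptic curve $E$ put
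\[
T=(E\times Z)/\langle(-1,\iota)\rangle .
\]
This is a smooth fivefold with numerically trivial canonical class and infinite fundamental group.

By the Lefschetz theorem, $H^1(Z)=H^3(Z)=0$ and $H^2(Z)$ is spanned by the hyperplane class. Hence $b_1(T)=b_3(T)=0$ and $H^2(T)$ has type $(1,1)$. So $T$ satisfies all the conditions on Hodge numbers in Theorem~\ref{thm:F}. By Theorem~\ref{thm:K}, no projective deformation of $T$ has a model over $\QQ$ with everywhere good reduction.
\end{exmp}

\begin{remark}\label{rem:open}
We do not know whether the additional hypotheses in Theorem~\ref{thm:K} can be removed. The simplest case left open is a quotient $(E\times Z)/\langle(-1,\iota)\rangle$, where $Z$ is a Calabi--Yau manifold of odd dimension at least five and $\iota$ is a free involution acting trivially on $H^*(Z,\QQ)$. Then $H^1(E)$ does not contribute to the cohomology of the quotient, and our argument gives no information.
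\end{remark}

\end{document}
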